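\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mS}{\mathbb S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\ep}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Critical metrics for the first Dirac eigenvalue]
{Existence of critical metrics for the first Dirac eigenvalue in a conformal class}
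\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The normalized first positive Dirac eigenvalue of a closed spin manifold is unbounded in every conformal class, and the known existence theorem for minimizers requires a strict inequality of Aubin type. We construct critical points without this inequality. If the Dirac operator is invertible, the conformal class contains a critical generalized metric whenever the dimension is at most $8$, or the manifold is locally conformally flat, or it has mod $2$ homology in one of the degrees $1,\dots,4$. On locally conformally flat manifolds, in particular on surfaces, we obtain for a suitable orientation a solution of the spinorial Yamabe equation which is a first eigenspinor. The proofs rest on an analogue of Obata's theorem: on the standard conformal sphere, every critical metric is round.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
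\tableofcontents

\section{Introduction}

We prove existence theorems for critical points of the functional
\[
 E(\tilde g):=\beta^{-1}\lambda_1^+(D_{\tilde g})^n\vol(M,\tilde g),\qquad \tilde g\in[g].
\]
Here $(M,g)$ is a closed connected Riemannian spin manifold of dimension $n\ge2$, and $\lambda_1^+$ is the first positive eigenvalue of the Dirac operator. The constant $\beta:=(n/2)^n\vol(\mS^n)$ is chosen so that $E=1$ on the round sphere. As usual in this subject, we admit generalized metrics $\tilde g=f^2g$, where $f\ge0$ may have zeros. Such a metric is \emph{critical} if it has eigenspinors $\psi_1,\dots,\psi_m$ for $\lambda_1^+$ with
\begin{equation}\label{eq.EL}
 |\psi_1|_{\tilde g}^2+\dots+|\psi_m|_{\tilde g}^2=1 .
\end{equation}
This is the Euler--Lagrange equation of $E$, see \cite{KMP,Mar} and Subsection~\ref{ss.crit}. The factor $f$ of a critical metric is continuous, and it is smooth and positive on a dense open set.

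\begin{theorem}\label{th.low}
If $n\le 8$ and $D_g$ is invertible, then $[g]$ contains a critical metric.
\end{theorem}

In the following situations a single eigenspinor suffices.

\begin{theorem}\label{th.single}
Assume that $D_g$ is invertible, and that either $(M,g)$ is locally conformally flat, or $n\le4$ and $M$ is not simply connected. If $n\equiv3\bmod 4$, we allow the orientation to be reversed. Then the spinorial Yamabe equation
\begin{equation}\label{eq.SY}
 D_g\psi=|\psi|^{2/(n-1)}\psi
\end{equation}
has a $C^1$ solution with $0<\int_M|\psi|^{2n/(n-1)}\,dv^g<2\beta$ which is an eigenspinor for the first positive eigenvalue of the metric $|\psi|^{4/(n-1)}g$.
\end{theorem}

Theorem~\ref{th.low} is the case $l=n$ of a result that applies in all dimensions.

\begin{theorem}\label{th.main}
Assume that $D_g$ is invertible, and that either $(M,g)$ is locally conformally flat, or $H_l(M;\Z_2)\neq0$ for some $l\ge1$ with
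\[
 \frac1l+\frac1{n-1}>\frac14 .
\]
Then $[g]$ contains a critical metric.
\end{theorem}

The inequality holds for every $n$ if $l\le4$. By Poincar\'e duality, the theorem also covers all manifolds of dimension at most $12$ other than mod $2$ homology spheres. All three results depend on a uniqueness theorem.

\begin{theorem}\label{th.obata}
Every critical metric in the standard conformal class of $\mS^n$, $n\ge2$, is round.
\end{theorem}

These results have their origin in three problems. The first is to find a preferred metric in $[g]$ by means of the Dirac spectrum. Ammann and Jammes \cite{AJ} showed that $\sup E=\infty$, so maximizing is of no use. The infimum lies in $(0,1]$ by \cite{Lott,Am03,AGHM}, and Ammann \cite{Am09} proved that it is attained, by a solution of \eqref{eq.SY}, if $\inf E<1$. For locally conformally flat manifolds this inequality holds when the mass endomorphism has a positive eigenvalue \cite{AHM}. However, that endomorphism vanishes on all surfaces and on flat tori, for example. For other metrics there is no counterpart to Aubin's theorem either. Wei and Xu \cite{WX} recently showed that the Weyl curvature can raise the energy of a concentrated Killing spinor, and they reported a gap in an earlier argument for $\inf E<1$ in dimensions $n\ge6$. Apart from minimizers, the solutions of \eqref{eq.SY} that we know of come from symmetry or from perturbations of the round sphere \cite{IX,WX}. The existence theorems for higher eigenvalues in \cite{Mar} also assume strict inequalities. Our theorems make no assumption on the value of $\inf E$.

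The second problem is the classification of the solutions of \eqref{eq.SY} on $\mS^n$, which are the possible blowup profiles. For the scalar Yamabe equation, positivity and Obata's theorem leave only the standard profile. Spinors have no sign, and \eqref{eq.SY} has many solutions on $\mS^n$. Borrelli, Malchiodi and Wu \cite{BMW} classified those of least energy, and energy gaps on spheres are the topic of the preprint \cite{Xu}. Theorem~\ref{th.obata} has no hypothesis on the energy. It shows that belonging to the first eigenvalue is an adequate substitute for positivity.

The third problem is the construction of surfaces of constant mean curvature with given conformal type. For $n=2$, the spinorial Weierstrass representation \cite{Fr,Am09} turns a solution of \eqref{eq.SY} into such a surface, with induced metric $|\psi|^4g$. Since the theta constants of a Riemann surface do not all vanish, there is always a spin structure without harmonic spinors. Theorem~\ref{th.single} therefore has the following consequence.

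\begin{corollary}
For every closed Riemann surface $M$ there is a branched conformal immersion of its universal cover into $\R^3$ which has mean curvature $1$, is equivariant under a representation of $\pi_1(M)$ by translations, and has area less than $8\pi$ on a fundamental domain.
\end{corollary}

In positive genus, the area bound excludes branched covers of a round sphere.

Let us also say what is not proved. We do not treat $\lambda_1^+$ when $\ker D_g\ne0$. (The kernel is trivial for positive scalar curvature, and for generic metrics if the index obstruction vanishes \cite{ADH}.) In Theorems~\ref{th.low} and~\ref{th.main} we do not show that $m=1$. For $n\ge9$ we do not know whether the hypothesis on the homology can be dropped.

The main idea is to apply the barycenter method of Bahri and Coron \cite{BC} to the space of volume measures, rather than to a space of spinors. Only first eigenspinors then occur as blowup profiles, and by Theorem~\ref{th.obata} compactness can fail only at integer values of $E$. The topological scheme of Section~\ref{sec.proof} is adapted from \cite{BC} and from Bahri and Brezis \cite{BB}, who treated scalar equations on manifolds under restrictions on the dimension or the topology; see \cite{MN} for a recent application. For Theorem~\ref{th.obata} we combine a new test spinor with the refined Kato inequality which underlies \cite{Hi,FL}. The test spinor was suggested by Lichnerowicz's upper bound for eigenvalues of $D^2$ in terms of twistor spinors, see \cite{BFGK}.

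\section{Preliminaries}

\subsection{Notations}
From here on $D=D_g$ is invertible, and $G:=D^{-1}$. We put
\[
 p:=\frac{2n}{n-1},\qquad q:=\frac{2n}{n+1},\qquad N(\Psi):=|\Psi|^{p-2}\Psi .
\]
Thus $1/p+1/q=1$ and $n(p-2)=p$. An \emph{$m$-spinor} is an $m$-tuple of spinor fields, on which operators act componentwise. We write $\langle\cdot,\cdot\rangle$ for the real part of the Hermitian product, $(\cdot,\cdot)$ for its integral, and $B_x(r)$ for a ball. The letters $c,C$ denote positive constants.

The operator $G:L^q\to W^{1,q}\subset L^p$ is bounded, and $c_G$ denotes its norm from $L^q$ to $L^p$. It is a classical pseudodifferential operator of order $-1$. With $d=d(x,x')$, its kernel satisfies
\begin{equation}\label{eq.green}
 |G(x,x')|+d\,|\nabla G(x,x')|\le Cd^{1-n},\qquad
 |G(x,x')|\ge c\,d^{1-n}\ \text{ for small } d .
\end{equation}
The Dirac operator $D_0$ of $\R^n$ is an isomorphism from $\dot W^{1,q}:=\{\Psi\in L^p:\nabla\Psi\in L^q\}$ onto $L^q$. Its inverse $G_0$ is convolution with Clifford multiplication by $-|x|^{-n}x/\vol(\mS^{n-1})$.

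\subsection{Generalized metrics}
For $0\le f\in L^n(M)$ we set, as in \cite{Am09},
\begin{equation}\label{eq.mu}
 \mu(f):=\sup\Big\{(G\phi,\phi)\ :\ \int |\phi|^2/f\le1\Big\},
\end{equation}
where $\phi$ has to vanish wherever $f$ does. Substituting $\phi=\sqrt f\,u$ shows that $\mu(f)$ is the top of the spectrum of $A_f:=\sqrt f\,G\sqrt f$ on $L^2$. In particular, it does not change if $m$-spinors are allowed. If $f$ is smooth and positive, conformal covariance gives $\lambda_1^+(D_{f^2g})=1/\mu(f)$. We take this as the definition of $\lambda_1^+$ in general.

By H\"older's inequality,
\begin{equation}\label{eq.holder}
 \|\sqrt f\,u\|_q\le\|f\|_n^{1/2}\|u\|_2 .
\end{equation}
Hence $\mu(f)\le c_G\|f\|_n$, and $f\mapsto A_f$ is uniformly norm continuous on bounded subsets of $L^n$. Approximation by bounded $f$ shows that $A_f$ is compact. By \eqref{eq.mu}, $\mu$ is monotone and homogeneous of degree one. For bounded sequences in $L^n$ it follows that
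\begin{equation}\label{eq.semi}
 \|(f_i'-f_i)_+\|_n\to0\quad\Longrightarrow\quad \mu(f_i')\le\mu(f_i)+o(1).
\end{equation}
The same definition on $\R^n$ gives a functional $\mu_0$, which also satisfies \eqref{eq.semi}. Under stereographic projection it corresponds to the functional $\mu$ of $\mS^n$.

The number $\mu(f)$ depends only on $[g]$ and on the measure $\nu=f^ndv^g$. We also write it as $\mu(\nu)$, and we define
\[
 \cV(\nu):=\beta\,\mu(\nu)^n .
\]
This is the volume of the round sphere with the same first eigenvalue. We shall often use that
\begin{equation}\label{eq.mono}
 \nu\ge t\nu'\quad\Longrightarrow\quad\cV(\nu)\ge t\,\cV(\nu').
\end{equation}
Let $\cD$ be the space of absolutely continuous probability measures on $M$, with the $L^1$ topology. On $\cD$ we have $E=1/\cV$.

\subsection{Critical metrics}\label{ss.crit}
\begin{definition}
A generalized metric $f^2g$ is \emph{critical of rank at most $m$} if, after $f$ has been multiplied by a positive constant, $\mu(f)=1$ and there is an $m$-spinor $\Psi\in W^{1,q}$ with
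\begin{equation}\label{eq.sys}
 D\Psi=f\Psi,\qquad f=|\Psi|^{p-2}.
\end{equation}
It is \emph{critical} if this holds for some $m$.
\end{definition}

Written in the metric $\tilde g=f^2g$, this is \eqref{eq.EL}. To see its variational meaning, let $\tilde g$ be smooth and $\int v\,dv^{\tilde g}=0$. Along $e^{2tv}\tilde g$, the derivatives of the branches issuing from $\lambda_1^+$ are the eigenvalues of the form $-\lambda_1^+\int v|\psi|^2$ on the eigenspace. By \eqref{eq.EL} this form is never definite.

If $\Psi\ne0$ solves \eqref{eq.sys}, then $\sqrt f\,\Psi$ is an eigenvector of $A_f$ with eigenvalue~$1$. So $f^2g$ is critical as soon as $\mu(f)\le1$.

\begin{lemma}\label{lem.reg}
A weak solution $\Psi\in L^p$ of \eqref{eq.sys} is $C^1$, and it is smooth outside its zero set. If $\Psi\neq0$, the zero set is nowhere dense.
\end{lemma}
\begin{proof}
Fix $r\in(p,\infty)$ and let $f_1=f1_{\{|\Psi|>t\}}$. For large $t$, the operator $Gf_1$ has norm less than $1$ on $L^p$ and on $L^r$. Since $(1-Gf_1)\Psi=G((f-f_1)\Psi)$ is bounded, $\Psi\in L^r$. The rest follows from the $L^r$ and Schauder estimates and from unique continuation.
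\end{proof}

\subsection{Normal coordinates}
Let $y$ be normal coordinates and $b:=(g_{ij})^{-1/2}$. The matrix $b$ is symmetric, $b-\mathrm{Id}=O(|y|^2)$, and $by=y$ by the Gauss lemma. Trivialize the spinor bundle by the orthonormal frame $\sum_jb_{ij}\partial_j$. Then, by \cite[Sections 3 and 4]{AGHM},
\begin{equation}\label{eq.BG}
 D=\sum_{i,j}b_{ij}\,e_i\cdot\partial_j+\Omega_1\cdot{}+\Omega_3\cdot{},
\end{equation}
where $\Omega_1=O(|y|)$ is a real vector field and $\Omega_3=O(|y|^3)$ is a $3$-form.

\subsection{The standard solution}
For $\ep>0$ and a constant unit spinor $\xi$ on $\R^n$ let
\[
 U_\ep(y):=\frac{n\ep}{\ep^2+|y|^2},\qquad
 \psi_\ep(y):=\frac{(n\ep)^{(n-1)/2}}{(\ep^2+|y|^2)^{n/2}}\,(\ep-y)\cdot\xi .
\]
One checks that $D_0\psi_\ep=U_\ep\psi_\ep$ and $|\psi_\ep|^2=U_\ep^{n-1}$. The metric $U_\ep^2\,dy^2$ is that of a round sphere of radius $n/2$, so $\int U_\ep^n=\beta$.

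\section{The sphere and the loss of compactness}

\subsection{A Liouville theorem}
The next proposition gives Theorem~\ref{th.obata} by stereographic projection.

\begin{proposition}\label{prop.liou}
Let $0\ne\Psi\in\dot W^{1,q}$ be an $m$-spinor on $\R^n$ with $D_0\Psi=f\Psi$, where $f=|\Psi|^{p-2}$. If $\mu_0(f)\le1$, then $f=U_\ep(\cdot-x_0)$ for some $\ep$ and $x_0$. In particular $\int|\Psi|^p=\beta$.
\end{proposition}

\begin{proof}
Transplanted to $\mS^n$, the spinor $\Psi$ is an $L^p$ solution away from the pole. A cut-off function at distance $r$ from the pole has gradient of $L^q$ norm $O(r^{(n-1)/2})$, so the equation holds weakly on all of $\mS^n$. By Lemma~\ref{lem.reg}, $\Psi$ is $C^1$ with $\Psi=O(|x|^{1-n})$ and $\nabla\Psi=O(|x|^{-n})$. Integration by parts yields
\[
 \int|\nabla\Psi|^2=\int|D_0\Psi|^2=\int f^{n+1}.
\]

\emph{Step 1: the Kato inequality.}
Let $T_i:=\partial_i\Psi+\frac1ne_i\cdot D_0\Psi$. Then $\sum e_i\cdot T_i=0$ and $|T|^2=|\nabla\Psi|^2-\frac1n|D_0\Psi|^2$. As $f$ is real, $\langle T_i,\Psi\rangle=\langle\partial_i\Psi,\Psi\rangle$. At a point where $\Psi\ne0$, choose the frame so that $\nabla|\Psi|$ is a nonnegative multiple of $e_1$. From $e_1\cdot T_1=-\sum_{i\ge2}e_i\cdot T_i$ we get
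\begin{equation}\label{eq.kato}
 |\nabla|\Psi||^2\le|T_1|^2\le\frac{n-1}n|T|^2 .
\end{equation}
The function $h:=f^{n/2}=|\Psi|^{n/(n-1)}$ is $C^1$, and its gradient vanishes where $f=0$. Elsewhere $|\nabla h|^2/f=(\frac n{n-1})^2|\nabla|\Psi||^2$. Since $\int|T|^2=\frac{n-1}n\int f^{n+1}$, integrating \eqref{eq.kato} gives
\begin{equation}\label{eq.h}
 \int|\nabla h|^2/f\le\int fh^2 .
\end{equation}

\emph{Step 2: the test spinor.}
For a constant unit spinor $\xi$ let
\[
 \phi:=\nabla h\cdot\xi+fh\,\xi .
\]
We have $G_0(\nabla h\cdot\xi)=h\xi$ and $G_0(fh\xi)=X\cdot\xi$, where $X$ is a bounded real vector field with $\Div X=-fh$. Clifford multiplication by real vectors is skew. So each of the two summands of $\phi$ is a null vector of the symmetric form $(G_0\cdot,\cdot)$, and
\[
 (G_0\phi,\phi)=2\int fh^2,\qquad \int|\phi|^2/f=\int|\nabla h|^2/f+\int fh^2 .
\]
The hypothesis $\mu_0(f)\le1$ now gives the reverse of \eqref{eq.h}. Therefore equality holds in \eqref{eq.kato} on $\{f>0\}$, and a multiple of $\phi$ attains the supremum $\mu_0(f)=1$. The latter implies $fG_0\phi=\phi$, that is,
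\begin{equation}\label{eq.X}
 \nabla h=fX,\qquad \Div X=-fh .
\end{equation}

\emph{Step 3: the equality case.}
If $n=2$, then $h=f$, and $\nabla f=fX$ shows that $f$ has no zeros. By \eqref{eq.X}, $-\sum_i\partial_i^2\log f=f^2$. The solutions of this equation with $\int f^2<\infty$ are the functions $U_\ep(\cdot-x_0)$, by \cite{CL}.

Let $n\ge3$, and put $a:=\nabla\log|\Psi|$ on $\{f>0\}$. Equality in \eqref{eq.kato} means that $T_1=|a|\Psi$ and $T_i=\frac1{n-1}e_i\cdot e_1\cdot T_1$ for $i\ge2$. In an arbitrary frame this reads
\[
 T_i=\frac n{n-1}\Big(a_i\Psi+\frac1n\,e_i\cdot a\cdot\Psi\Big).
\]
Equivalently, $\Theta:=\Psi/h$ satisfies the twistor equation $\partial_i\Theta+\frac1ne_i\cdot D_0\Theta=0$. As $n\ge3$, on each component of $\{f>0\}$ we have $\Theta=\Theta_0+x\cdot\Theta_1$ with constant $\Theta_0,\Theta_1$, see \cite{BFGK}. Thus
\[
 1/f=|\Theta|^2=|\Theta_0|^2+2\langle\Theta_0,x\cdot\Theta_1\rangle+|x|^2|\Theta_1|^2 .
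\]
The right side is locally bounded, so the component has no boundary point and equals $\R^n$. Since $f\in L^n$, we have $\Theta_1\ne0$. Hence $f$ is a constant multiple of some $U_\ep(\cdot-x_0)$, and \eqref{eq.X} forces the constant to be $1$.
\end{proof}

\subsection{Quantization}
The proof of the next statement follows the usual concentration argument; compare \cite{Is} for a single spinor. The additional point is that the condition on $\mu$ passes to every profile.

\begin{proposition}\label{prop.quant}
Let $\Psi_i$ be a bounded sequence of $m$-spinors in $W^{1,q}(M)$ with
\[
 \|D\Psi_i-N(\Psi_i)\|_q\to0,\qquad \mu(|\Psi_i|^{p-2})\to1,\qquad \int|\Psi_i|^p\to\beta E_0 .
\]
Then either there is a critical metric of rank at most $m$ with $E\le E_0$, or $E_0$ is an integer $k$ and a subsequence of $|\Psi_i|^pdv^g$ converges weakly to $\beta(\delta_{x_1}+\dots+\delta_{x_k})$. The points $x_j$ need not be distinct.
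\end{proposition}

\begin{proof}
We pass to subsequences without mention. Let $\Psi_i\to\Psi$ weakly and almost everywhere. Then $D\Psi=N(\Psi)$. Dominated convergence and \eqref{eq.semi} give $\mu(|\Psi|^{p-2})\le1$. If $\Psi\ne0$, the first alternative holds. So assume $\Psi=0$.

\emph{Step 1: localization.}
For a smooth function $\chi$, Rellich's theorem gives
\begin{equation}\label{eq.small}
 \|\chi\Psi_i\|_{W^{1,q}}\le C\|D(\chi\Psi_i)\|_q\le
 C\Big(\int_{\supp\chi}|\Psi_i|^p\Big)^{1/n}\|\chi\Psi_i\|_p+o(1).
\end{equation}
Hence $\Psi_i\to0$ in $W^{1,q}_{\rm loc}$ outside a finite set. Take normal coordinates at a point of this set. Let $\chi$ be a cut-off function equal to $1$ near it, whose support contains no other point of the set. We regard $\Phi_i:=\chi\Psi_i$ as a spinor on $\R^n$ and claim that
\begin{equation}\label{eq.flatPS}
 \|D_0\Phi_i-N(\Phi_i)\|_q\to0,\qquad\limsup\mu_0(|\Phi_i|^{p-2})\le1 .
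\end{equation}
The first assertion follows from $|(D-D_0)\Phi|\le C(|y||\nabla\Phi|+|\Phi|)$.

For the second, let $\phi$ be supported in a small ball $B_0(r)$, and write $D(\chi G_0\phi)=\phi+\phi'$. Then $|\phi'|\le C(|y||\nabla G_0\phi|+|G_0\phi|)$. On $B_0(2r)$ this has $L^q$ norm at most $Cr\|\phi\|_q$. Outside $B_0(2r)$ it is bounded by
\[
 C|y|^{1-n}\|\phi\|_1\le Cr^{1/2}|y|^{-n/2}\|\phi\|_q ,
\]
and $|y|^{-n/2}\in L^q_{\rm loc}$. So $\|\phi'\|_q\le Cr^{1/2}\|\phi\|_q$, and
\[
 |(G_0\phi,\phi)-(G\phi,\phi)|\le Cr^{1/2}\|\phi\|_q^2 .
\]
With \eqref{eq.holder} we obtain $\limsup\mu_0(1_{B_0(r)}|\Phi_i|^{p-2})\le1+Cr^{1/2}$. By \eqref{eq.semi} the factor $1_{B_0(r)}$ can be dropped, and \eqref{eq.flatPS} follows as $r\to0$.

\emph{Step 2: extraction of profiles.}
It remains to show the following: if $\Phi_i$ is bounded in $\dot W^{1,q}$ and satisfies \eqref{eq.flatPS}, then $v:=\lim\int|\Phi_i|^p$ is an integer multiple of $\beta$. Suppose $v>0$ and fix a small $v_0\in(0,v)$. The hypotheses are invariant under translations and conformal dilations, so we may assume that
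\[
 \int_{B_0(1)}|\Phi_i|^p=\sup_y\int_{B_y(1)}|\Phi_i|^p=v_0 .
\]
The weak limit $\Phi$ is nonzero, for otherwise the Euclidean version of \eqref{eq.small} would give $\Phi_i\to0$ in $L^p_{\rm loc}$. As above, $D_0\Phi=N(\Phi)$ and $\mu_0(|\Phi|^{p-2})\le1$. By Proposition~\ref{prop.liou}, $\int|\Phi|^p=\beta$.

The Brezis--Lieb lemma \cite{BL}, applied to $|\cdot|^p$ and to $N$, gives
\[
 \int|\Phi_i-\Phi|^p\to v-\beta,\qquad\|N(\Phi_i)-N(\Phi_i-\Phi)-N(\Phi)\|_q\to0 .
\]
Moreover, $(|\Phi_i-\Phi|-|\Phi_i|)_+$ is bounded by $|\Phi|$ and tends to $0$ almost everywhere, hence in $L^p$. Therefore $(|\Phi_i-\Phi|^{p-2}-|\Phi_i|^{p-2})_+\to0$ in $L^n$. By \eqref{eq.semi}, the sequence $\Phi_i-\Phi$ again satisfies \eqref{eq.flatPS}. We repeat the argument until $v=0$.
\end{proof}

\section{Deformation of volume measures}

\subsection{Convention}
Let $\cP\supset\cD$ be the space of all probability measures on $M$. We metrize its weak topology by the norm dual to $\max(\sup|v|,\operatorname{Lip}v)$. On $\cD$ this distance is at most the $L^1$ distance. For integers $k\ge1$ we set
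\begin{gather*}
 \mu_k:=(\beta k)^{-1/n},\qquad
 W_{k-1}:=\{\nu\in\cD:E(\nu)<k\}=\{\nu\in\cD:\mu(\nu)>\mu_k\},\\
 S_k:=\{\tfrac1k(\delta_{x_1}+\dots+\delta_{x_k}):x_j\in M\},\qquad
 \cN_k(\rho):=\{\nu\in\cD:\operatorname{dist}(\nu,S_k)<\rho\}.
\end{gather*}
The sets $W_{k-1}$ and $\cN_k(\rho)$ are open in $\cD$.

\subsection{One step}
The functional $\mu$ need not be differentiable. In place of a gradient flow we use a conditional gradient step in the style of Frank and Wolfe \cite{FW}. Let $\nu=f^ndv^g\in\cD$, and let $u$ be an $m$-spinor with $\|u\|_2=1$. We call $u$ \emph{$\tau$-optimal} if $a:=(A_fu,u)$ is positive and $a\ge\mu(\nu)-\tau$. For such $u$ we define
\[
 \phi:=\sqrt f\,u,\qquad\theta:=\|G\phi\|_p-a,\qquad
 \hat\phi:=N\Big(\frac{G\phi}{\|G\phi\|_p}\Big),\qquad\hat\nu:=|\hat\phi|^qdv^g\in\cD .
\]
Since $\|\phi\|_q\le1$, we have $0\le\theta\le2c_G$. Both $\theta$ and $\hat\nu$ are continuous in $(\nu,u)$, and they do not change when $u$ is multiplied by a complex number of modulus one.

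\begin{lemma}\label{lem.step}
For $0\le s\le\theta/(4c_G)$ we have $\mu((1-s)\nu+s\hat\nu)\ge a+s\theta$.
\end{lemma}
\begin{proof}
Write $\hat\nu=\hat f^ndv^g$ and $(1-s)\nu+s\hat\nu=f_s^ndv^g$. Then $f_s\ge(1-s)f+s\hat f$ and $\int|\hat\phi|^2/\hat f=1$. The expression $|\phi|^2/f$ is jointly convex in $(\phi,f)$. So $\phi_s:=(1-s)\phi+s\hat\phi$ satisfies $\int|\phi_s|^2/f_s\le1$. Finally,
\[
 (G\phi_s,\phi_s)=a+2s\theta+s^2(G(\hat\phi-\phi),\hat\phi-\phi)\ge a+2s\theta-4c_Gs^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem.PS}
Let $\nu_i\in\cD$ with $E(\nu_i)\to E_0<\infty$. Let $u_i$ be $\tau_i$-optimal $m$-spinors with $\tau_i\to0$ and $\theta_i\to0$. If there is no critical metric of rank at most $m$ with $E\le E_0$, then $E_0$ is a positive integer $k$, and a subsequence of $\nu_i$ converges in $\cP$ to a point of $S_k$.
\end{lemma}
\begin{proof}
We have $E_0>0$ because $\mu\le c_G$ on $\cD$. Both $a_i$ and $\|G\phi_i\|_p$ tend to $\bar\mu:=(\beta E_0)^{-1/n}$. The unit vector $G\phi_i/\|G\phi_i\|_p$ of $L^p$ pairs to $1$ with $\hat\phi_i$ and to $1-o(1)$ with $\phi_i$. By uniform convexity, $\|\phi_i-\hat\phi_i\|_q\to0$. In particular $\|\phi_i\|_q\to1$.

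The function $|\phi_i|^q=(f_i^n)^{1/(n+1)}(|u_i|^2)^{n/(n+1)}$ lies between $f_i^n$ and $|u_i|^2$. By the inequality of arithmetic and geometric means,
\[
 (f_i^{n/2}-|u_i|)^2\le f_i^n+n|u_i|^2-(n+1)|\phi_i|^q .
\]
The integral of the right side tends to $0$. Hence $f_i^n-|\phi_i|^q\to0$ in $L^1$, and so $\nu_i-\hat\nu_i\to0$ in $L^1$.

Now let $\Psi_i:=\bar\mu^{-(n-1)/2}G\phi_i/\|G\phi_i\|_p$. Then $D\Psi_i-N(\Psi_i)\to0$ in $L^q$, and $|\Psi_i|^pdv^g=\beta E_0\hat\nu_i$. Furthermore $\mu(|\Psi_i|^{p-2})=\mu(\hat\nu_i)/\bar\mu\to1$. Proposition~\ref{prop.quant} applies.
\end{proof}

Applying the two lemmas to a minimizing sequence, we recover Ammann's theorem \cite{Am09} in the following form:
\begin{equation}\label{eq.W0}
 \text{if no critical metric of rank one has $E<1$, then } W_0=\emptyset .
\end{equation}

\subsection{Families}
The next lemma is the only reason for allowing $m>1$.

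\begin{lemma}\label{lem.select}
Let $K$ be a finite simplicial complex. Put $m=1$ if $\dim K\le2$, and $m=\dim K+1$ otherwise. Let $t\mapsto\nu_t$ be a continuous map $K\to\cD$ with $\mu(\nu_t)>0$, and let $\tau>0$. Then there are $\tau$-optimal $m$-spinors $u_t$ for which $\theta_t$ and $\hat\nu_t$ are continuous in $t$.
\end{lemma}
\begin{proof}
We may assume $\tau<\min\mu(\nu_t)$. Write $A_t$ for the operator belonging to $\nu_t$, and subdivide $K$ so that $\|A_t-A_{t'}\|<\tau/6$ on each simplex. Then the \emph{defect} $\mu(\nu_t)-(A_tu,u)$ of a fixed unit vector $u$ varies by less than $\tau/3$ on each simplex. At each vertex $v$ choose a unit spinor $u_v$ of defect zero.

Suppose $\dim K>2$. After a barycentric subdivision, the vertices can be colored with $m$ colors in such a way that those of each simplex have different colors. Let $t_v$ be the barycentric coordinates of $t$. For each $v$ with $t_v>0$, put $\sqrt{t_v}\,u_v$ into the component given by the color of $v$. This defines a continuous family of unit vectors with defect less than $\tau$.

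Suppose $\dim K\le2$. It suffices to find a continuous family of complex lines $[u_t]$. For $0<\lambda<\mu(\nu_v)$ consider the set of lines on which the Rayleigh quotient of $A_v$ exceeds $\lambda$. Shrinking the spectral components with eigenvalue $\le\lambda$ is a deformation retraction of this set onto a finite-dimensional complex projective space. So the set is connected and simply connected. We can therefore extend the family over each edge with defect less than $\tau/3$, measured at one of its vertices. We can then extend it over each triangle with defect less than $2\tau/3$, measured at one of its vertices. The defect at $t$ is less than $\tau$.
\end{proof}

\begin{proposition}\label{prop.def}
Let $k\ge1$ and $\rho>0$. Assume that there is no critical metric of rank at most $m$ with $E<k+1$. Then there is $\eta>0$ with the following property. Let $K$ be a finite complex with $\dim K\le\max(2,m-1)$, let $L\subset K$ be closed, and let $\Gamma:K\to W_k$ be continuous with
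\begin{equation}\label{eq.L}
 \Gamma(L)\subset\{\mu\ge\mu_k-\eta\}\cap\big(W_{k-1}\cup\cN_k(\rho/2)\big).
\end{equation}
Then there is a continuous map $\Gamma':K\to Y:=W_{k-1}\cup\cN_k(\rho)$ such that $\Gamma'|_L$ and $\Gamma|_L$ are homotopic in $Y$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem.PS} there is $\theta_0>0$ such that $\theta\ge\theta_0$ whenever $|\mu(\nu)-\mu_k|\le\theta_0$, $\nu\notin\cN_k(\rho/2)$ and $u$ is $\theta_0$-optimal. Put
\[
 s_0:=\min\{1,\rho/4,\theta_0/(4c_G)\},\qquad\eta:=s_0\theta_0/4 .
\]
By a \emph{step} we mean the following operation: choose $\tau$-optimal spinors by Lemma~\ref{lem.select}, and move $\nu_t=\Gamma(t)$ linearly to $(1-s_t)\nu_t+s_t\hat\nu_t$.

We first achieve $\mu\ge\mu_k-3\eta$ on all of $K$ without moving $L$. Suppose that $\underline\mu:=\min\mu\circ\Gamma$ is smaller than this. As $\underline\mu>\mu_{k+1}$, Lemma~\ref{lem.PS} provides $\theta_1>0$ such that $\theta\ge\theta_1$ whenever $\underline\mu\le\mu(\nu)\le\mu_k-\eta$ and $u$ is $\theta_1$-optimal. Let $\chi:\R\to[0,1]$ be continuous, equal to $1$ below $\mu_k-2\eta$ and to $0$ above $\mu_k-\eta$. Make a step with
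\[
 \tau\le\min\{\theta_1,\eta,\theta_1^2/(8c_G)\},\qquad s_t=\chi(\mu(\nu_t))\,\theta_t/(4c_G).
\]
By Lemma~\ref{lem.step}, $\mu$ grows by at least $\theta_1^2/(8c_G)$ where it was at most $\mu_k-2\eta$. Elsewhere it remains at least $\mu_k-3\eta$. Finitely many such steps suffice.

We make one last step, with $\tau<\eta$ and $s_t=\min\{s_0,\theta_t/(4c_G)\}$. Points of $\cN_k(\rho/2)$ move by at most $2s_0$, so they stay in $\cN_k(\rho)$. Any other point ends in $W_{k-1}$. This is clear if $\mu>\mu_k+\theta_0$. Otherwise $\theta_t\ge\theta_0$, and the new value of $\mu$ is at least $\mu_k-3\eta-\tau+s_0\theta_0>\mu_k$. Finally, $\Gamma(L)\setminus\cN_k(\rho/2)$ is a compact subset of $W_{k-1}$. By Lemma~\ref{lem.step} it stays in $W_{k-1}$ during the whole step if $\tau$ is small enough.
\end{proof}

\section{Spherical blowups}

\subsection{Definition of the metrics}
For $x\in M$ choose $g_x\in[g]$, depending smoothly on $x$ and equal to $g$ at $x$, whose determinant in normal coordinates $y$ at $x$ is $1+O(|y|^4)$. Such a family is given by the construction of conformal normal coordinates \cite[Section 5]{LP}. If $g$ is locally conformally flat, we take $g_x$ flat near $x$. (For $n\ge3$ the flat conformal factor is determined by its $1$-jet at $x$. For $n=2$ take it radial with respect to a metric of constant curvature.) Fix $r_0>0$ such that these properties hold on $|y|\le2r_0$ for all $x$.

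Extend $U_\ep$ to $M$ by reading $|y|$ as the $g_x$-distance from $x$, and define
\[
 \nu_{x,\ep}:=\frac{U_\ep^n\,dv^{g_x}}{\int_MU_\ep^n\,dv^{g_x}}\in\cD .
\]
This measure is continuous in $(x,\ep)$, and it tends to $\delta_x$ in $\cP$, uniformly in $x$, as $\ep\to0$. Errors will be measured by
\[
 \alpha=\alpha(\ep):=\begin{cases}
 \ep^{n-1}&\text{if $n\le4$ or $g$ is locally conformally flat},\\
 \ep^4|\log\ep|^2&\text{otherwise.}\end{cases}
\]
All estimates below are for small $\ep$, and they are uniform in the base points.

\subsection{One sphere}
We work in the metric $g_x$. Let $\chi$ be a radial cut-off function, equal to $1$ for $|y|\le r_0$ and to $0$ for $|y|\ge2r_0$. Put
\[
 \psi:=\chi\psi_\ep,\qquad\phi:=U_\ep\psi,\qquad R:=D\psi-\phi,\qquad I:=\int|\phi|^2/U_\ep=(\phi,\psi).
\]
Both $I$ and $\int_MU_\ep^n$ differ from $\beta$ by at most $C\ep^n+C\int_{|y|<2r_0}|y|^4U_\ep^n$, and the second term is absent if $g_x$ is flat near $x$. So both are $\beta+o(\alpha)$. From $G\phi=\psi-GR$ we get
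\begin{equation}\label{eq.Q}
 (G\phi,\phi)=I+Q_\ep(x,\xi),\qquad Q_\ep(x,\xi):=(GR,R)-(R,\psi).
\end{equation}
Testing \eqref{eq.mu} with $\phi$ gives
\begin{equation}\label{eq.one}
 \cV(\nu_{x,\ep})\ge1+\frac nI\,Q_\ep(x,\xi)-o(\alpha).
\end{equation}
Let $\zeta=\zeta(\ep):=\sup_{x,\xi}|Q_\ep(x,\xi)|$. Part (b) of the next lemma is a form of the mass criterion of \cite{AHM}.

\begin{lemma}\label{lem.one}
\begin{enumerate}[\rm(a)]
\item We have $\|R\|_q^2+\zeta\le C\alpha$. In particular, there is $C_0>0$ with $\cV(\nu_{x,\ep})\ge1-C_0\alpha$.
\item Let $n\le4$, or let $g$ be locally conformally flat. If $W_0$ is empty both for $D$ and for $-D$, then $\zeta=o(\ep^{n-1})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\psi_\ep=F(|y|)(\ep-y)\cdot\xi$. Since $b$ is symmetric and $by=y$, formula \eqref{eq.BG} gives
\[
 R=\nabla\chi\cdot\psi_\ep+\chi F\tr(b-\mathrm{Id})\,\xi+(\Omega_1+\Omega_3)\cdot\psi .
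\]
The condition on the determinant implies $\tr(b-\mathrm{Id})=O(|y|^4)$. The vector fields $\nabla\chi$ and $\Omega_1$ do not contribute to $\langle R,\psi\rangle$. Hence
\[
 |R|\le C|y|\,U_\ep^{(n-1)/2},\qquad|\langle R,\psi\rangle|\le C|y|^3U_\ep^{n-1}.
\]
By integration, $\|R\|_q^2$ and $|(R,\psi)|$ are $O(\ep^{n-1})$ for $n\le4$, $O(\ep^4|\log\ep|^2)$ for $n=5$, and $O(\ep^4)$ for $n\ge6$. In the conformally flat case $R=\nabla\chi\cdot\psi_\ep=O(\ep^{(n-1)/2})$. This proves (a).

In the situation of (b), the spinors $\ep^{(1-n)/2}\psi$ and $\ep^{(1-n)/2}R$ converge away from $x$ to
\[
 \psi^0:=-n^{(n-1)/2}\chi|y|^{-n}y\cdot\xi\qquad\text{and}\qquad R^0:=D\psi^0|_{M\setminus\{x\}} .
\]
For $n\le4$ we have the majorants $|y|^{2-n}\in L^q$ and $|y|^{5-2n}\in L^1$. In the conformally flat case $R$ vanishes for $|y|\le r_0$. So, uniformly in $(x,\xi)$,
\[
 \ep^{1-n}Q_\ep(x,\xi)\to Q^0(x,\xi):=(GR^0,R^0)-(R^0,\psi^0).
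\]
If $W_0=\emptyset$, then $Q^0\le0$ by \eqref{eq.one}. The operator $-D$ is obtained by changing the sign of Clifford multiplication, and all our arguments apply to it. This change replaces $(\psi^0,R^0,G)$ by $(-\psi^0,R^0,-G)$, and thus $Q^0$ by $-Q^0$. Hence $Q^0=0$.
\end{proof}

\subsection{Two spheres}
\begin{lemma}\label{lem.two}
Let $d:=d(x,x')\ge\ep$ and $t:=\ep/d$. Then
\[
 \cV(\nu_{x,\ep}+\nu_{x',\ep})\ge1+c\,\ep^{n-1}|G(x',x)|-C\big(\zeta+t\alpha+t^{n-1/2}\big)-o(\alpha).
\]
\end{lemma}
\begin{proof}
Fix $c_1>0$ so small that the ball $|y|<c_1d$ always lies in $\{|y|<r_0\}$ and in the $g$-ball $B_x(d/4)$. Let $\phi_0$ be the restriction of $\phi$ to this ball, and let $\phi_1:=\phi-\phi_0$. Then $\|\phi_1\|_q^q+(\psi,\phi_1)\le Ct^n$. By \eqref{eq.Q} and Lemma~\ref{lem.one}(a),
\begin{align*}
 (G\phi_0,\phi_0)&=(G\phi,\phi)-2(\psi-GR,\phi_1)+(G\phi_1,\phi_1)\\
 &\ge I-\zeta-C\big(t^n+\alpha^{1/2}t^{(n+1)/2}\big)\ge I-\zeta-C(t^n+t\alpha).
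\end{align*}
Define $\phi_0'$ and $I'$ in the same way from $x'$ and a unit spinor $\xi'$. We transfer both spinors to the metric $g$ by conformal covariance. This does not change the integrals in \eqref{eq.mu}, and it multiplies spinors and volume elements by factors $1+O(|y|)$.

On its ball, $\phi_0=\ep^{(n-1)/2}\ep^{-n}\Phi(y/\ep)$, where
\[
 \Phi(z)=n^{(n+1)/2}(1+|z|^2)^{-n/2-1}(1-z)\cdot\xi .
\]
We have $\int\Phi=c_2\xi$ with $c_2>0$, and $\int|z|^{1/2}|\Phi|<\infty$. By \eqref{eq.green}, on the product of the two balls the kernel of $G$ differs from $G(x',x)$ by at most $Cd^{1-n}((|y|+|y'|)/d)^{1/2}$. Therefore
\[
 (G\phi_0,\phi_0')=c_2^2\,\ep^{n-1}\langle G(x',x)\xi,\xi'\rangle+O(t^{n-1/2}).
\]
Choose $\xi,\xi'$ so that the scalar product equals the operator norm $|G(x',x)|$. If $\nu_{x,\ep}+\nu_{x',\ep}=f^ndv^g$, then, the supports being disjoint,
\[
 \int|\phi_0+\phi_0'|^2/f\le(\beta+o(\alpha))^{1/n}(I+I').
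\]
The lemma follows by testing \eqref{eq.mu} with $\phi_0+\phi_0'$.
\end{proof}

\begin{lemma}\label{lem.close}
There is $c_0>0$ such that, for small $\ep$,
\[
 d(x,x')\le c_0\,\ep\,\alpha^{-1/(n-1)}\quad\Longrightarrow\quad\cV(\nu_{x,\ep}+\nu_{x',\ep})\ge1+3C_0\alpha .
\]
\end{lemma}
\begin{proof}
The hypothesis gives $d\le c_0$ and $t^{n-1}\ge c_0^{1-n}\alpha$. For small $c_0$ the lower bound in \eqref{eq.green} applies. By Lemma~\ref{lem.two}, there is then a constant $t_0>0$ such that $\cV\ge1+ct^{n-1}-C\alpha$ for $t\le t_0$. This suffices if $c_0$ is small. If $d\le\ep/t_0$, then $\nu_{x',\ep}\ge c\,\nu_{x,\ep}$, and \eqref{eq.mono} gives $\cV\ge(1+c)(1-C_0\alpha)$.
\end{proof}

\section{Proof of the existence theorems}\label{sec.proof}

The space $S_k$ is the $k$-th symmetric product of $M$. It is a compact polyhedron, hence a neighborhood retract in $\cP$. For given $k$, we always choose $\rho$ so that there is a retraction $r$ of the $\rho$-neighborhood of $S_k$ onto $S_k$.

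\subsection{Proof of Theorem~\ref{th.single}}
A closed simply connected locally conformally flat manifold is conformal to $\mS^n$ by Kuiper's theorem \cite{Ku}, and there the standard solution has the required properties. So let $\pi_1(M)\ne1$.

If $n\not\equiv3\bmod4$, a real linear isometry of the spinor bundle anticommutes with $D$. If $n\equiv3\bmod4$, then $-D$ is the Dirac operator for the opposite orientation. It thus suffices to find a critical metric of rank one with $E<2$ for one of the operators $D$ and $-D$. Suppose there is none. By \eqref{eq.W0} and Lemma~\ref{lem.one}(b), we have $W_0=\emptyset$ and $\zeta=o(\ep^{n-1})$.

Fix $x_0\in M$. For $\xi\neq0$, the spinor $G(\cdot,x_0)\xi$ is harmonic on $M\setminus\{x_0\}$ and does not vanish identically. Its zero set has Hausdorff dimension at most $n-2$ by B\"ar's theorem \cite{Baer}. Take an immersed noncontractible loop and replace it by a generic parallel copy. We obtain a noncontractible loop $\gamma$ in $M\setminus\{x_0\}$ along which $G(\cdot,x_0)\ne0$. By \eqref{eq.one} and Lemma~\ref{lem.two}, there is $c>0$ such that
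\[
 \cV(\nu_{x,\ep})\ge1-o(\ep^{n-1}),\qquad
 \cV(\nu_{\gamma(z),\ep}+\nu_{x_0,\ep})\ge1+4c\,\ep^{n-1}
\]
for all $x\in M$ and $z\in\mS^1$. Define a map on the closed unit disc by
\[
 \Gamma(sz):=s\,\nu_{\gamma(z),\ep}+(1-s)\,\nu_{x_0,\ep},\qquad 0\le s\le1 .
\]
By \eqref{eq.mono},
\[
 \cV(\Gamma(sz))\ge\begin{cases}
 (\frac12-c\,\ep^{n-1})(1+4c\,\ep^{n-1})&\text{if }|s-\frac12|\le c\,\ep^{n-1},\\[2pt]
 (\frac12+c\,\ep^{n-1})(1-o(\ep^{n-1}))&\text{otherwise.}\end{cases}
\]
Both bounds exceed $1/2$ for small $\ep$, so $\Gamma$ takes values in $W_1$.

For small $\ep$, the boundary circle $L$ satisfies \eqref{eq.L} with $k=1$. Proposition~\ref{prop.def} with $m=1$ shows that the loop $z\mapsto\nu_{\gamma(z),\ep}$ is contractible in $\cN_1(\rho)$. But its image under $r$ is homotopic to $\gamma$ in $S_1=M$. This is a contradiction.\qed

\subsection{Barycenter classes}
We turn to Theorem~\ref{th.main}. In the locally conformally flat case we take $l=n$. In all cases $H_l(M;\Z_2)\ne0$ and
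\begin{equation}\label{eq.cond}
 \alpha(\ep)^{\frac1l+\frac1{n-1}}=o(\ep).
\end{equation}
Homology and cohomology have coefficients in $\Z_2$ from now on. By Thom's theorem \cite{Th}, there are a closed connected $l$-manifold $V$ and a smooth map $j:V\to M$ with $j_*[V]\ne0$.

Let $\cB_k$ be the space of probability measures on $V$ supported on at most $k$ points. Realize $V$ as a polyhedron in a Euclidean space. The moments of order at most $2k$ then embed $(\cB_k,\cB_{k-1})$ as a pair of compact semialgebraic sets, so this pair can be triangulated. The difference $\cB_k\setminus\cB_{k-1}$ is a manifold of dimension $d_k:=k(l+1)-1$, and $\cB_{k-1}$ has codimension $l+1\ge2$. Hence the sum of all $d_k$-simplices is a cycle $[\cB_k]$.

Consider the continuous maps
\[
 \iota_\ep:\cB_k\to\cD,\qquad\sigma=\sum_it_i\delta_{v_i}\ \mapsto\ \sum_it_i\,\nu_{j(v_i),\ep}.
\]
By \eqref{eq.mono} and Lemma~\ref{lem.one}(a),
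\begin{equation}\label{eq.max}
 \cV(\iota_\ep\sigma)\ge(1-C_0\alpha)\max_it_i .
\end{equation}
So $\iota_\ep(\cB_k)\subset W_k$ for all small $\ep$ with $(k+1)C_0\alpha(\ep)<1$. These $\ep$ form an interval, and therefore they all define the same class
\[
 z_k:=(\iota_\ep)_*[\cB_k]\in H_{d_k}(W_k).
\]
Theorem~\ref{th.main} follows at once from the next two propositions.

\begin{proposition}\label{prop.vanish}
There is $k$ with $z_k=0$.
\end{proposition}

\begin{proposition}\label{prop.nonvanish}
If $[g]$ contains no critical metric, then $z_k\ne0$ for all $k\ge1$.
\end{proposition}

\subsection{The vanishing part}
\begin{proof}[Proof of Proposition~\ref{prop.vanish}]
Let $\ep$ be small and $k:=\lfloor1/(4C_0\alpha)\rfloor$. Then $\iota_\ep$ represents $z_k$. We claim that
\begin{equation}\label{eq.drop}
 \iota_\ep(\cB_k)\subset W_{k-1}.
\end{equation}
Write $\sigma=\sum_{i=1}^kt_i\delta_{v_i}$, allowing zero weights. If $kt_i\ge1+2C_0\alpha$ for some $i$, then $\cV(\iota_\ep\sigma)>1/k$ by \eqref{eq.max}. Otherwise the numbers $1+2C_0\alpha-kt_i$ are positive and have mean $2C_0\alpha$. So at least $k/2$ indices satisfy $kt_i\ge1-2C_0\alpha$. As $\dim V=l$, two of the corresponding points $j(v_i)$ have distance at most $Ck^{-1/l}\le C\alpha^{1/l}$. By \eqref{eq.cond}, Lemma~\ref{lem.close} applies to them, and
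\[
 \cV(\iota_\ep\sigma)\ge\frac{(1-2C_0\alpha)(1+3C_0\alpha)}k>\frac1k .
\]
This proves \eqref{eq.drop}.

For $\nu,\nu'\in\cD$ and $s\in[0,1]$, \eqref{eq.mono} implies
\[
 \cV((1-s)\nu+s\nu')\ge\max\Big\{\frac{1-s}{E(\nu)},\frac s{E(\nu')}\Big\}\ge\frac1{E(\nu)+E(\nu')}.
\]
We have $\max E\circ\iota_\ep<k$. If $\nu'=\nu_{x,\ep'}$ with $\ep'$ small enough, the straight line homotopy from $\iota_\ep$ to the constant map $\nu'$ therefore stays in $W_k$. Hence $z_k=0$.
\end{proof}

\subsection{The nonvanishing part}
\begin{proof}[Proof of Proposition~\ref{prop.nonvanish}]
Assume $z_k=0$. We show that $k\ge2$ and $z_{k-1}=0$, which proves the proposition by induction.

\emph{Step 1: deformation.}
Put $\cN:=\cN_k(\rho)$ and $Y:=W_{k-1}\cup\cN$. Let $\eta$ be given by Proposition~\ref{prop.def} for $m=d_k+2$. For small $\ep$ write $\iota:=\iota_\ep$, and consider the compact set
\[
 Z:=\{\sigma\in\cB_k:\iota\sigma\notin W_{k-1}\}.
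\]
By \eqref{eq.max}, every $\sigma\in Z$ has $k$ distinct atoms, each of weight $1/k+o(1)$ as $\ep\to0$. For $\sigma=\sum t_i\delta_{v_i}\in\cB_k\setminus\cB_{k-1}$ let $\pi(\sigma):=\frac1k\sum\delta_{j(v_i)}\in S_k$. We fix $\ep$ so small that $\mu\circ\iota\ge\mu_k-\eta$ on $\cB_k$ and $\operatorname{dist}(\iota\sigma,\pi\sigma)<\rho/2$ on $Z$. The latter inequality persists on a relatively compact open neighborhood $O$ of $Z$ in the manifold $\cB_k\setminus\cB_{k-1}$. Thus $\iota(O)\subset\cN$, and linear interpolation shows that $r\circ\iota|_O$ is homotopic to $\pi|_O$.

Since $z_k=0$, the map $\iota$ extends to a map $K\to W_k$, where $K\supset\cB_k$ is a finite complex of dimension at most $d_k+1$ in which $[\cB_k]$ bounds. Proposition~\ref{prop.def} with $L=\cB_k$ gives
\begin{equation}\label{eq.zeroY}
 \iota_*[\cB_k]=0\quad\text{in }H_{d_k}(Y).
\end{equation}
If $k=1$, then $W_0=\emptyset$ by \eqref{eq.W0}, so $Y=\cN$ and $O=V$. Applying $r$ to \eqref{eq.zeroY} gives $j_*[V]=0$, which is false. Hence $k\ge2$.

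Let $[O]\in H_{d_k}(O,O\setminus Z)$ be the fundamental class along $Z$. Excision gives isomorphisms
\[
 H_*(O,O\setminus Z)\cong H_*(\cB_k,\cB_k\setminus Z),\qquad
 H_*(\cN,\cN\cap W_{k-1})\cong H_*(Y,W_{k-1}).
\]
So \eqref{eq.zeroY} implies
\begin{equation}\label{eq.zeroN}
 \iota_*[O]=0\quad\text{in }H_{d_k}(\cN,\cN\cap W_{k-1}).
\end{equation}

\emph{Step 2: a cohomology class on $S_k$.}
Let $\cK$ be an Eilenberg--MacLane space $K(\Z_2,l)$ which is a topological abelian group. Choose $w:M\to\cK$ representing a class that is nonzero on $j_*[V]$. The map
\[
 S_k\to\cK,\qquad\tfrac1k\textstyle\sum_i\delta_{x_i}\mapsto\sum_iw(x_i),
\]
defines a class $\omega\in H^l(S_k)$. Fix $v_0\in V$, and let $O_0\subset O$ be the closed submanifold, of codimension $l$, of the measures which have an atom at $v_0$. We claim that $\pi^*\omega\in H^l(O)$ is Poincar\'e dual to $O_0$.

As $O$ is relatively compact, there is a closed ball $B$ around $v_0$ which contains at most one atom of each $\sigma\in O$. The map $w\circ j$ is homotopic to the collapse $V\to B/\partial B=\mS^l$, followed by a generator $\mS^l\to\cK$ that sends the base point to $0$. Hence $\pi^*\omega$ is the pullback of the generator of $H^l(\mS^l)$ under the map which sends $\sigma$ to its atom in $B$, or to the base point if there is none. This map has $v_0$ as a regular value, with preimage $O_0$. The claim follows.

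Thus $\iota^*r^*\omega\cap[O]=[O_0]$. By \eqref{eq.zeroN} and the naturality of the cap product,
\begin{equation}\label{eq.zeroO}
 \iota_*[O_0]=0\quad\text{in }H_{d_k-l}(Y,W_{k-1}).
\end{equation}

\emph{Step 3: the boundary.}
Map the cone over $\cB_{k-1}$ to $\cB_k$ by $(\sigma,s)\mapsto(1-s)\sigma+s\delta_{v_0}$. This gives a chain of dimension $d_{k-1}+1=d_k-l$. Its boundary is $[\cB_{k-1}]$, which lies in $\cB_k\setminus Z$. The preimage of $O$ in the cone is mapped homeomorphically onto $O_0$. So the chain represents $[O_0]$ in $H_*(\cB_k,\cB_k\setminus Z)$. Applying the boundary map of the pair $(Y,W_{k-1})$ to \eqref{eq.zeroO}, we obtain $\iota_*[\cB_{k-1}]=0$ in $H_*(W_{k-1})$. That is, $z_{k-1}=0$.
\end{proof}

This completes the proof of Theorem~\ref{th.main}. Theorem~\ref{th.low} follows because $H_n(M;\Z_2)\neq0$, and $\frac1n+\frac1{n-1}>\frac14$ for $n\le8$.

\end{document}
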